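\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\se}{\mathsf{e}}
\newcommand{\SUCC}{\mathit{SUCC}}
\newcommand{\GOOD}{\mathit{GOOD}}
\newcommand{\AliceKey}{\mathit{AliceKey}}
\newcommand{\BobKey}{\mathit{BobKey}}
\newcommand{\Eve}{\mathit{Eve}}
\newcommand{\ParQKD}{\textnormal{ParQKD}}

\title{Parallel Device-Independent Quantum Key Distribution\\ at High Rate}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
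\maketitle

\begin{abstract}
\noindent
In parallel device-independent quantum key distribution, each user gives all $N$ inputs to an untrusted device at once. Jain, Miller and Shi showed that a key can be generated in this model, but the rates certified by them and by later authors are very small. We prove a single-letter key rate for an arbitrary Bell experiment, with exponentially small security error. The rate is positive whenever the standard one-way rate against i.i.d.\ attacks is positive, and it approaches that rate as the errors in the raw key vanish. For the CHSH experiment with error rate $Q$, it is positive up to $Q=7.1\%$ and is at least $1-O(\sqrt{Q}\log^{3/2}(1/Q))$ bits per game. An attack shows that protocols of the same type cannot exceed $1-\sqrt{Q}$. We also obtain noise-tolerant parallel randomness expansion.
\end{abstract}

\section{Introduction}

Quantum key distribution (QKD) lets two parties agree on a secret key without computational assumptions. In its device-independent (DI) form, which goes back to Ekert~\cite{Ekert} and Mayers and Yao~\cite{MY}, the parties do not trust their quantum equipment, and they infer secrecy from the violation of a Bell inequality. The theory is well developed for \emph{sequential} devices, which must answer each input before they see the next~\cite{VV}. Entropy accumulation~\cite{DFR,ARV} shows that the standard protocols then achieve the same asymptotic rate as they do against independent and identically distributed (i.i.d.) attacks.

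A \emph{parallel} device receives all $N$ of its inputs together, and each output may depend on all of them. Jain, Miller and Shi~\cite{JMS} gave the first security proof in this model. It uses the Magic Square game and yields $\Omega(N)$ key bits at some constant noise level. Neither constant is explicit, and the estimates in that proof give a rate below $10^{-6}$ bits per game.\footnote{The gap $0.00035$ in \cite[Proposition 4.1]{JMS} certifies less than $0.005$ bits for each of the $\epsilon N$ raw key bits. Reconciliation is charged $h(2\epsilon)$ per bit, which forces $\epsilon<2\cdot10^{-4}$.} Vidick~\cite{Vidick} gave a simpler argument through anchored games, and Jain and Kundu~\cite{JK} allowed a small linear amount of communication between the devices. Their rates are powers of the gap of a guessing game, with unspecified constant factors. Marwah and Dupuis~\cite{MD} treated the CHSH game using its von Neumann entropy bound. Their proof ties the rate to the security error: error $\widetilde O(\epsilon)$ comes with rate $\Omega(\epsilon^{192})$. Both \cite{JK} and \cite{MD} note that parallel randomness expansion is open.

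This paper asks how much the parallel model really costs. We show that it costs nothing in noise tolerance, and nothing in rate in the limit of an error-free raw key. At positive noise there is a real cost for protocols of the usual type, and for CHSH we determine its order up to a polylogarithmic factor.

\subsection{The protocol and the main statements}

Fix finite input alphabets $\mathcal X,\mathcal Y$ and output alphabets $\mathcal A,\mathcal B$. Fix also a pair of \emph{key inputs} $(x^*,y^*)$ and a \emph{key map} $f\colon\mathcal A\to\mathcal K$, where $|\mathcal K|\ge2$. Honest devices implement independent copies of a quantum behavior $p(a,b\mid x,y)$. The inputs are drawn from distributions $\mu$ on $\mathcal X$ and $\nu$ on $\mathcal Y$ with positive rational entries. Put
\[
\bar p(x,y,a,b)=\mu(x)\nu(y)p(a,b\mid x,y),\qquad q=\mu(x^*)\nu(y^*).
\]
Let $\se=\se(p)$ be the entropy $H(f(A)\mid B)$ under $p(\cdot,\cdot\mid x^*,y^*)$. This is the honest cost of reconciliation per key symbol. The protocol $\ParQKD$ appears in Figure~\ref{fig:protocol}.

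\begin{figure}[ht]
\fbox{\parbox{0.96\textwidth}{
\textbf{Parallel Key Distribution Protocol ($\ParQKD$)}

\medskip
\textit{Parameters:} $p,\mu,\nu$ as above, a fraction $s\in(0,1)$, a small $\eta>0$, and the number of games $N$. Set $k=\lceil\eta N\rceil$ and $m=\lfloor sN\rfloor$.

\medskip
\textit{Procedure:}
\begin{enumerate}
\item Alice draws $X_1,\dots,X_N$ independently from $\mu$, enters them all into her device $D_1$, and obtains $A_1,\dots,A_N$. Bob does the same with $\nu$ and $D_2$, obtaining $Y_1,\dots,Y_N$ and $B_1,\dots,B_N$.
\item Alice announces a uniformly random set $T$ of $k$ positions, and a uniformly random sequence $J_1,\dots,J_m$ of distinct positions outside $T$.
\item The tuples $(X_i,Y_i,A_i,B_i)$ with $i\in T$ are announced. The protocol aborts if their empirical distribution differs from $\bar p$ by more than $\eta$ in some entry.
\item For $t=1,\dots,m$, the inputs at $J_t$ are announced. If they equal $(x^*,y^*)$, Alice sets $R_t=f(A_{J_t})$ and Bob sets $R'_t=B_{J_t}$. Otherwise $R_t=R'_t=\bot$.
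\item The raw keys are $\AliceKey=R_{1\dots m}$ and $\BobKey=R'_{1\dots m}$.
\end{enumerate}}}
\caption{The protocol. The inputs at the remaining $N-k-m$ positions are not announced.}
\label{fig:protocol}
\end{figure}

We use the device model of \cite{JMS}, enlarged by the leakage model of \cite{JK}.
\begin{enumerate}[{Assumption} 1.]
\item The devices and the adversary Eve are quantum systems of arbitrary finite dimension, in an arbitrary joint state.
\item Alice and Bob have private randomness, trusted classical computation, and an authenticated public channel.
\item During step 1, the devices and Eve may communicate interactively, provided that the transcript is classical and has at most $2^{\eta N}$ possible values. Nothing else leaves the laboratories except the announcements.
\end{enumerate}
Let $\Eve$ denote Eve's quantum system together with this transcript and all announcements. Let $\SUCC$ be the event that the protocol does not abort.

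The rate is expressed through a single game in which the state may depend slightly on Alice's input.

\begin{definition}\label{def:strategy}
A \emph{strategy} consists of unit vectors $\{\phi_x\}_{x\in\mathcal X}$ of a tripartite register $\hat A\hat B\hat E$, measurements $\{P^x_a\}_a$ on $\hat A$, and measurements $\{P'^y_b\}_b$ on $\hat B$.
\begin{itemize}
\item Its \emph{behavior} is $\langle\phi_x|P^x_a\otimes P'^y_b|\phi_x\rangle$.
\item Its \emph{dependence} is $I(X:\hat B\hat E)$, where $X\sim\mu$ and the state is $\phi_X$.
\item Its \emph{entropy} is $H(f(A)\mid\hat E)$, where $A$ is the outcome of $\{P^{x^*}_a\}$ on $\phi_{x^*}$.
\end{itemize}
Let $\sH^\zeta_\mu(p,\lambda)$ be the infimum of the entropy over strategies with dependence at most $\lambda+\zeta$ and behavior entrywise within $\zeta$ of $p$. Let $\sH_\mu(p,\lambda)=\lim_{\zeta\downarrow0}\sH^\zeta_\mu(p,\lambda)$. Define $\sH(p)$ in the same way using only \emph{ordinary} strategies, for which all $\phi_x$ are equal.
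\end{definition}

The function $\sH^\zeta_\mu(p,\lambda)$ takes values in $[0,\log|\mathcal K|]$ and is nonincreasing in $\zeta$ and in $\lambda$. The difference $\sH(p)-\se(p)$ is the usual Devetak--Winter rate against i.i.d.\ attacks~\cite{DW,PAB}. Our main result is stated in the same form as \cite[Theorem 1.2]{JMS}.

\begin{theorem}\label{thm:main}
Fix $p,\mu,\nu,s$, and let
\begin{equation}\label{eq:rate}
\lambda(u)=\frac{q\,\se\,u}{1-u},\qquad
\sR=q\int_0^s\Big[\sH_\mu\big(p,\lambda(u)\big)-\frac{\se}{1-u}\Big]\,du .
\end{equation}
Let $\xi>0$. For every sufficiently small $\eta>0$ and all $N\ge N_0(\eta)$, the following holds with $\delta=2^{-\eta^5N}$. Honest devices abort with probability at most $\delta$. For arbitrary devices, either $\Prob(\SUCC)<\delta$ or
\begin{equation}\label{eq:main}
H^\delta_{\min}(\AliceKey\mid\Eve,\SUCC)-H^\delta_0(\AliceKey\mid\BobKey,\SUCC)\ \ge\ (\sR-\xi)N .
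\end{equation}
\end{theorem}

Standard reconciliation and privacy amplification~\cite{Renner} turn (\ref{eq:main}) into a key of $(\sR-\xi)N-O(\log(1/\delta))$ bits with security error $O(\delta)$. The rate counts all $N$ games, including those that are discarded. Write $\sR(p)$ for the supremum of $\sR$ over $\mu,\nu,s$.

\begin{corollary}\label{cor:iid}
\textnormal{(a)} If $\sH(p)>\se(p)$, then $\sR(p)>0$.

\textnormal{(b)} If $\se(p)=0$ and $p_j\to p$ are quantum behaviors, then $\liminf_j\sR(p_j)\ge\sH(p)$.
\end{corollary}

For example, take the ideal Magic Square behavior with $x^*=y^*=1$ and $f(a)=a_1$. Then $\se=0$, and $\sH=1$ by rigidity~\cite{WBMS}. So the honest devices of \cite{JMS} yield a rate that tends to one bit per game as their noise vanishes.

For CHSH the bound can be made explicit. Let $p_0$ be the behavior of an EPR pair on which Alice measures $\sigma_z,\sigma_x$ for $x=0,1$, and Bob measures $(\sigma_z+\sigma_x)/\sqrt2$, $(\sigma_z-\sigma_x)/\sqrt2$, $\sigma_z$ for $y=0,1,2$. The key inputs are $(0,2)$ and $f(a)=a$. The depolarized behavior $p_Q=(1-2Q)p_0+2Q\cdot\frac14$ has bit error rate $Q$.

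\begin{theorem}\label{thm:chsh}
We have $\sR(p_Q)>0$ for all $Q\le0.071$. Moreover $\sR(p_{0.01})\ge0.03$, $\sR(p_{0.001})\ge0.2$, and
\[
\sR(p_Q)\ \ge\ 1-O\big(\sqrt Q\,\log^{3/2}(1/Q)\big)\qquad\text{as }Q\to0 .
\]
\end{theorem}

The threshold $7.1\%$ is that of the standard sequential protocol~\cite{ARV}. The sequential rate is $1-O(Q\log(1/Q))$, and the next theorem shows that our larger loss is not an artifact of the proof.

\begin{theorem}\label{thm:attack}
Let $0<Q\le1/4$, let $\mu,\nu$ be input distributions for the CHSH experiment, and put $r=\min\{1-\sqrt Q,\ (1-q)/(2Q)\}$. There are non-communicating parallel devices for which the following hold with probability $1-o(1)$ as $N\to\infty$.
\begin{enumerate}[(a)]
\item The empirical distribution of the $N$ games is within $o(1)$ of $\bar p_Q$.
\item For every set of positions with inputs $(0,2)$, Alice's outputs on that set lie in a list of size $2^{(r+o(1))N}$ which Eve can compute from the set.
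\end{enumerate}
\end{theorem}

This bounds by $r$ the rate of any protocol that uses such inputs, accepts on the basis of single-game frequencies, and extracts its key from Alice's outputs at announced key positions. In particular $\sR(p_Q)\le1-\sqrt Q$. It also shows that spot-checking with $q\to1$, the usual choice for sequential devices, gives a vanishing rate for parallel ones.

Finally, at low noise our inputs have little entropy, so the protocol expands randomness by an arbitrarily large constant factor.

\begin{corollary}\label{cor:expansion}
For every $\xi>0$ there are $Q,c>0$ and, for all large $N$, a parallel protocol with a uniform seed of at most $\xi N$ bits and the following properties. It accepts $N$ independent copies of $p_Q$ with probability at least $1-2^{-cN}$. If arbitrary devices are accepted with probability at least $2^{-cN}$, then the output has $2^{-cN}$-smooth min-entropy at least $(1-\xi)N$, conditioned on Eve, the seed, and acceptance.
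\end{corollary}

These results are asymptotic, and we have not optimized $\delta$ or $N_0$. At moderate noise there is still a wide gap between Theorems~\ref{thm:chsh} and~\ref{thm:attack}.

\subsection{Overview of the analysis and techniques}

The information-theoretic approach to parallel repetition conditions on the outcomes of $t$ games and embeds a fresh game in a random unused position. It is due to Raz~\cite{Raz}, and was developed for entangled players in \cite{CS,JPY,CWY}. Marwah and Dupuis~\cite{MD} used such an embedding to bound the von Neumann entropy of each new output, and we do so too. The conditioning is normally charged $O(t)$ bits of information about the unused inputs. This restricts $t$ to a small fraction of $N$, and with it the rate. Two observations let us go further.

First, we condition on Alice's key symbols but not on Bob's. This reveals nothing to Alice's side about Bob's unused inputs. Bob's side can already narrow those symbols down to a list of about $2^{tq\se}$ strings, so it learns at most about $tq\se$ bits on Alice's unused inputs. The charge is therefore the cost of reconciliation, however long the key is. Spread over $N-t$ positions, it gives $\lambda(t/N)$. This is close in spirit to Rao's analysis of classical projection games~\cite{Rao}, where one player's answer determines the other's.

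Second, we need to pass from von Neumann entropy to min-entropy with exponentially small error. The entropy accumulation theorem does not apply to parallel devices, but the R\'enyi chain rule behind it, due to Dupuis, Fawzi and Renner~\cite{DFR}, holds for every state. It evaluates each increment in a tilted state. We show that the tilt is a physical post-selection which succeeds with probability $2^{-O((\alpha-1)N)}$, where $\alpha$ is the R\'enyi order. The embedding argument tolerates such an event.

We borrow from \cite{JMS} the step of counting the announced inputs in the entropy and subtracting them at the end. Measuring input dependence by mutual information is familiar from the study of Bell's theorem~\cite{BG}. Sandfuchs and Renner~\cite{SR} have recently used subsampling to remove the Markov conditions from entropy accumulation, for devices that act sequentially.

\paragraph{Organization.} Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:entropy} proves the post-selection form of the chain rule. Section~\ref{sec:single} treats a single game, and Section~\ref{sec:security} proves Theorem~\ref{thm:main} and Corollary~\ref{cor:iid}. The appendices contain the CHSH estimates, the attack, and the proof of Corollary~\ref{cor:expansion}.

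\section{Notation and Preliminaries}\label{sec:prelim}

Logarithms are in base $2$, and $h$ is the binary entropy. Registers are finite-dimensional. Superscripts denote marginals, and we identify a unit vector with its state when taking them. Powers of a positive semidefinite operator are taken on its support. We write $X_{1\dots t}$ for $X_1\cdots X_t$, and $\mu(\mathbf x)=\prod_i\mu(x_i)$ for a string $\mathbf x$. Let $\Sigma=\mathcal X\times\mathcal Y\times\mathcal A\times\mathcal B$.

A \emph{filter} is an operator $G$ with $G^*G\le I$. On a state $\rho$ it succeeds with probability $\Tr[G\rho G^*]$, and the \emph{filtered state} is the normalization of $G\rho G^*$.

Let $F(\rho,\sigma)=\|\sqrt\rho\sqrt\sigma\|_1$, and let $D(\rho\|\sigma)$ be the relative entropy. We use the standard facts that $\arccos F$ is a metric and that
\begin{equation}\label{eq:DF}
D(\rho\|\sigma)\ge-2\log F(\rho,\sigma).
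\end{equation}
By Uhlmann's theorem, for unit vectors $\phi,\phi'$ of $VW$ there is a unitary $U$ on $V$ with $\langle\phi'|U|\phi\rangle=F(\phi^W,\phi'^W)$. In particular $\|U\phi-\phi'\|^2=O(D(\phi'^W\|\phi^W))$. See \cite{Tom} for background.

We use Hoeffding's inequality~\cite{Hoeffding} in the following form. A sum of $n$ bits, drawn independently or without replacement from a fixed population, deviates from its mean by more than $a$ with probability at most $2e^{-2a^2/n}$.

\section{Entropy quantities}\label{sec:entropy}

The min-entropy $H_{\min}(W\mid E)_\rho$ is the largest $a$ such that $\rho\le2^{-a}I\otimes\sigma$ for some state $\sigma$ of $E$. Its smooth version $H^\delta_{\min}$ is the maximum over subnormalized states within purified distance $\delta$. For classical $W,W'$, the quantity $H_0^\delta(W\mid W')$ is the least $\ell$ such that, after removing probability mass at most $\delta$, each value of $W'$ leaves at most $2^\ell$ values of $W$. For $\alpha\in(1,2]$, the sandwiched R\'enyi entropy is
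\[
H_\alpha(W\mid E)_\rho=\frac1{1-\alpha}\log\Tr\big[\big((\rho^E)^{-\kappa}\rho\,(\rho^E)^{-\kappa}\big)^\alpha\big],\qquad\kappa=\frac{\alpha-1}{2\alpha}.
\]
It is at most $\log|W|$.

\begin{proposition}[{\cite[Lemmas B.9 and B.10]{DFR}}]\label{prop:DFR}
For every state of $WE$ and every $\delta\in(0,1)$,
\begin{align}
H_\alpha(W\mid E)&\ge H(W\mid E)-(\alpha-1)\log^2(1+2|W|)&&\text{if }1<\alpha<1+\tfrac1{\log(1+2|W|)},\label{eq:cont}\\
H^\delta_{\min}(W\mid E)&\ge H_\alpha(W\mid E)-\frac{\log(2/\delta^2)}{\alpha-1}&&\text{if }1<\alpha\le2.\label{eq:smooth}
\end{align}
\end{proposition}

We also use the Alicki--Fannes inequality~\cite{Winter}: if two states are within trace distance $\epsilon\le1/2$, their values of $H(W\mid E)$ differ by $O(\epsilon\log(|W|/\epsilon))$, whatever the dimension of $E$.

For a state $\rho$ of $XE$ with $X$ classical, define the \emph{deficit} of $X$ relative to $\mu$ by
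\[
\df_\mu(X\mid E)=D(\rho^{XE}\|\mu\otimes\rho^E)=\mathbb E\log\frac1{\mu(X)}-H(X\mid E).
\]

\begin{lemma}\label{lem:deficit}
\begin{enumerate}[(a)]
\item $\df_\mu(X\mid E)\ge I(X:E)$, and the deficit does not increase under channels on $E$.
\item $\df_{\mu\times\nu}(XY\mid E)=\df_\mu(X\mid E)+\df_\nu(Y\mid XE)$.
\item $\sum_{i=1}^n\df_\mu(X_i\mid E)\le\df_{\mu^n}(X_{1\dots n}\mid E)$.
\item If $\rho^{XE}\le\mu\otimes\Xi$ for an operator $\Xi\ge0$, then $\df_\mu(X\mid E)\le\log\Tr\Xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
The deficit equals $I(X:E)+D(\rho^X\|\mu)$, which with data processing gives (a). Part (b) is the chain rule, and (c) follows from (a) and (b). For (d), put $\sigma=\Xi/\Tr\Xi$. Then $\df_\mu(X\mid E)=D(\rho\|\mu\otimes\sigma)-D(\rho^E\|\sigma)$. The first term is at most $\log\Tr\Xi$ because the logarithm is operator monotone.
\end{proof}

\subsection{The R\'enyi chain rule as a post-selection}

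Identity (\ref{eq:chain}) below is a form of the chain rule in \cite[Section 3]{DFR}. What we need in addition is that the tilted state comes from a filter whose success probability is not too small.

\begin{proposition}\label{prop:chain}
Let $\rho$ be a state of $WVLE$ in which $W,V,L$ are classical and $L$ is independent of $WE$. Let $1<\alpha\le2$. There are filters $G_w$ on $E$ such that $\sum_w|w\rangle\langle w|\otimes G_w$ succeeds with probability at least $|W|^{1-\alpha}$, and the filtered state $\omega$ satisfies
\begin{equation}\label{eq:chain}
H_\alpha(WV\mid LE)_\rho=H_\alpha(W\mid E)_\rho+H_\alpha(V\mid WLE)_\omega .
\end{equation}
Each $G_w$ is block diagonal with respect to any classical part of $E$.
\end{proposition}

\begin{proof}
Let $\pi$ be the distribution of $L$, and write the blocks of $\rho$ as $\pi(l)\rho^l_{wv}$. By independence, $\rho_w=\sum_v\rho^l_{wv}$ does not depend on $l$. With $\sigma=\rho^E$, define
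\[
\tau_w=\sigma^{-\kappa}\rho_w\sigma^{-\kappa},\qquad
\tau^l_{wv}=\sigma^{-\kappa}\rho^l_{wv}\sigma^{-\kappa},\qquad
G_w=\tau_w^{(\alpha-1)/2}\sigma^{-\kappa}.
\]
The assertion on block structure is clear from these formulas.

Since $\rho_w\le\sigma$, we have $\tau_w\le\sigma^{1-2\kappa}=\sigma^{1/\alpha}$. The power $\alpha-1\in(0,1]$ is operator monotone, so $\tau_w^{\alpha-1}\le\sigma^{2\kappa}$. Hence $G_w^*G_w\le I$. Also $G_w\rho_wG_w^*=\tau_w^\alpha$, so the success probability is
\[
\theta=\sum_w\Tr\tau_w^\alpha=2^{(1-\alpha)H_\alpha(W\mid E)_\rho}\ge|W|^{1-\alpha}.
\]
The corresponding blocks of $\omega$ are $\omega_w=\tau_w^\alpha/\theta$ and $\omega^l_{wv}=\tau_w^{(\alpha-1)/2}\tau^l_{wv}\tau_w^{(\alpha-1)/2}/\theta$. As $\tau^l_{wv}\le\tau_w$, the supports are nested, and $\omega_w^{-\kappa}\omega^l_{wv}\omega_w^{-\kappa}=\theta^{-1/\alpha}\tau^l_{wv}$. Therefore
\[
2^{(1-\alpha)H_\alpha(V\mid WLE)_\omega}=\theta^{-1}\sum_{l,w,v}\pi(l)\Tr(\tau^l_{wv})^\alpha=\theta^{-1}\,2^{(1-\alpha)H_\alpha(WV\mid LE)_\rho},
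\]
which is (\ref{eq:chain}).
\end{proof}

\section{A Single Game with an Input-Dependent State}\label{sec:single}

The security proof will produce pure states in which the inputs, like the outputs, are measurement outcomes. We first convert such a state into a strategy in the sense of Definition~\ref{def:strategy}. The use of Uhlmann's theorem follows \cite{CS,JPY}, but we apply it only on Bob's side.

\begin{proposition}\label{prop:single}
Fix $p,\mu,\nu$ and $\lambda_{\max}$. There is a function $\zeta=\zeta(\beta)$, tending to $0$ with $\beta$, such that the following holds for all small $\beta$ and all $\lambda\in[0,\lambda_{\max}]$. Let $\phi$ be a unit vector of $\hat A\hat B\hat E$, and let $(X,A)$ and $(Y,B)$ be the outcomes of projective measurements on $\hat A$ and $\hat B$. Suppose that
\begin{enumerate}[(i)]
\item the distribution of $(X,Y,A,B)$ is entrywise within $\beta$ of $\bar p$;
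\item $\df_\mu(X\mid\hat B\hat E)\le\lambda+\beta$, with $\hat B$ unmeasured;
\item $\df_\nu(Y\mid\hat A\hat E)\le\beta$, with $\hat A$ unmeasured.
\end{enumerate}
Let $R=f(A)$ if $(X,Y)=(x^*,y^*)$, and $R=\bot$ otherwise. Then
\[
H(R\mid XY\hat E)-\df_{\mu\times\nu}(XY\mid\hat E)\ \ge\ q\,\sH^\zeta_\mu(p,\lambda)-\lambda-\zeta .
\]
\end{proposition}

\begin{proof}
Write $\Pi_x,\Pi_a,\Pi_y,\Pi_b$ for the commuting projectors onto the individual outcomes. Let $\phi_x$ and $\phi'_y$ be the normalizations of $\Pi_x\phi$ and $\Pi_y\phi$. By (i), the distributions $\mu',\nu'$ of $X,Y$ are within $O(\beta)$ of $\mu,\nu$, so their entries are bounded below.

By (iii), $\sum_y\nu'(y)D(\phi_y'^{\hat A\hat E}\|\phi^{\hat A\hat E})\le\beta$. Hence there are unitaries $U_y$ on $\hat B$ with
\begin{equation}\label{eq:uhl}
\|U_y\phi-\phi'_y\|=O(\sqrt\beta).
\end{equation}
Consider the strategy with states $\phi_x$ and measurements $\{\Pi_a\}_a$ and $\{U_y^*\Pi_bU_y\}_b$. Its behavior is
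\[
\frac{\|\Pi_x\Pi_a\Pi_bU_y\phi\|^2}{\mu'(x)}=\frac{\Prob(x,a,b\mid y)}{\mu'(x)}+O(\sqrt\beta)=p(a,b\mid x,y)+O(\sqrt\beta).
\]
By (ii), its dependence is at most
\[
\sum_x\mu(x)D(\phi_x^{\hat B\hat E}\|\phi^{\hat B\hat E})\le(1+O(\beta))\sum_x\mu'(x)D(\phi_x^{\hat B\hat E}\|\phi^{\hat B\hat E})\le\lambda+O(\beta).
\]
So its entropy is at least $\sH_\mu^{O(\sqrt\beta)}(p,\lambda)$.

The state $\phi$ conditioned on $(x^*,y^*)$ is the normalization of $\Pi_{x^*}\phi'_{y^*}$. By (\ref{eq:uhl}) it is within $O(\sqrt\beta)$ of $U_{y^*}\phi_{x^*}$, and $U_{y^*}$ affects neither $A$ nor $\hat E$. The pair $(x^*,y^*)$ has probability $q+O(\beta)$, so the Alicki--Fannes inequality gives
\[
H(R\mid XY\hat E)\ge q\,\sH_\mu^{O(\sqrt\beta)}(p,\lambda)-O\big(\sqrt\beta\log(1/\beta)\big).
\]
Finally, Lemma~\ref{lem:deficit}(a,b) gives $\df_{\mu\times\nu}(XY\mid\hat E)\le\lambda+2\beta$.
\end{proof}

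As the dependence vanishes we recover the usual single-game entropy.

\begin{proposition}\label{prop:limit}
If $p_j\to p$ and $\lambda_j\to0$, then $\liminf_j\sH_\mu(p_j,\lambda_j)\ge\sH(p)$.
\end{proposition}

\begin{proof}
For each $j$, choose a strategy with dependence at most $\lambda_j+1/j$, behavior within $1/j$ of $p_j$, and entropy at most $\sH_\mu(p_j,\lambda_j)+1/j$. By (\ref{eq:DF}) and the triangle inequality, $F(\phi_x^{\hat B\hat E},\phi_{x^*}^{\hat B\hat E})\to1$ for every $x$. So there are unitaries $U_x$ on $\hat A$, with $U_{x^*}=I$, such that $\|U_x\phi_{x^*}-\phi_x\|\to0$. Replace every state by $\phi_{x^*}$, and $P^x_a$ by $U_x^*P^x_aU_x$. This gives ordinary strategies with the same entropies, and their behaviors converge to $p$.
\end{proof}

For CHSH there is a quantitative version. For $Q\ge0$ let
\[
g(Q)=1-h\Big(\tfrac12-\tfrac12\sqrt{2(1-2Q)^2-1}\Big)\quad\text{if }\sqrt2(1-2Q)\ge1,\qquad g(Q)=0\quad\text{otherwise}.
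\]
This function is continuous and nonincreasing. Pironio et al.~\cite{PAB} (see also \cite{ARV}) proved that an ordinary strategy with CHSH value $2\sqrt2(1-2Q)$ has entropy at least $g(Q)$. Input dependence acts like additional noise.

\begin{proposition}\label{prop:chsh}
Let $Q\le1/10$ and $\mu=(1-\gamma,\gamma)$. Suppose that $\Lambda=\lambda\ln2/(\gamma(1-\gamma))$ is less than $1$. Then $\sH_\mu(p_Q,\lambda)\ge g(Q[\Lambda])$, where
\[
Q[\Lambda]=\left(\sqrt{\frac{\Lambda}{2(1-\Lambda)}}+\sqrt{Q+\frac{2\Lambda}{3(1-\Lambda)}}\right)^2 .
\]
\end{proposition}

The proof is in Appendix~\ref{app:chsh}.

\section{Security Proof}\label{sec:security}

We open the positions $J_1,J_2,\dots$ one at a time. We show that the next position carries the expected entropy even after a filter is applied (Proposition~\ref{prop:step}), and then we add up the contributions using Proposition~\ref{prop:chain}.

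Throughout this section, $O(\cdot)$ hides constants that depend only on the alphabets and on $p,\mu,\nu,s$. We assume that $\eta$ is small and that $N$ is large in terms of $\eta$. All estimates are uniform in the devices and in $t$.

\subsection{An intermediate process}

\paragraph{Purification.} Give Eve a purification of the initial state, so that the initial state is a unit vector $\psi$. Dilate all local operations to isometries, and let the inputs be prepared in superposition. Once the transcript $c$ of Assumption 3 is fixed, each party applies a product of isometries and projectors that depends only on $c$ and on that party's input. So the branch $c$ of the state after step 1 is an unnormalized vector
\begin{gather*}
\Psi_c=(K^1_c\otimes K^2_c\otimes K^3_c)\psi,\\
K^1_c=\sum_{\mathbf x}\sqrt{\mu(\mathbf x)}\,|\mathbf x\rangle\otimes K^1_{c,\mathbf x},\qquad
K^2_c=\sum_{\mathbf y}\sqrt{\nu(\mathbf y)}\,|\mathbf y\rangle\otimes K^2_{c,\mathbf y},
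\end{gather*}
where all the operators $K$ have norm at most $1$. The vector $\Psi_c$ lies in $\tilde A\tilde BE$. Here $\tilde A$ is Alice's whole laboratory, including her input and output registers, $\tilde B$ is Bob's, and $E$ is Eve's quantum system. Measuring the input and output registers in the standard basis reproduces the protocol.

\paragraph{Labels.} Since $\mu$ and $\nu$ are rational, we can partition a set of some fixed size $M$ into classes of sizes $M\mu(x)\nu(y)$. For the analysis, draw a label $C_t$ with fresh randomness, uniformly from the class of $(X_{J_t},Y_{J_t})$. Put
\[
W_t=(C_t,R_t),\qquad E_t=\big(E,\ c,\ T,\ (X_i,Y_i,A_i,B_i)_{i\in T},\ J_{1\dots t}\big).
\]
The register $W_t$ has size $d=M(|\mathcal K|+1)\ge3$. Note that $\Eve$ can be computed from $C_{1\dots m}E_m$.

\paragraph{Sampling.} Let $U_t$ be the set of \emph{unopened} positions, those outside $T\cup\{J_1,\dots,J_t\}$. For a set $I$ of positions, let $n_I\in\mathbb R^\Sigma$ count the occurrences of each tuple $(x,y,a,b)$ in $I$. Let $\GOOD_t$ be the event that
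\[
\Big\|n_I-\frac{|I|}{N}\,n_{\{1,\dots,N\}}\Big\|_\infty\le\eta^2N\qquad\text{for }I=T,\ \{J_1,\dots,J_t\},\ U_t .
\]

\begin{lemma}\label{lem:sampling}
Let $0\le t\le m$. Then $\Prob(\neg\GOOD_t)\le6|\Sigma|e^{-2\eta^4N}$. There are lists $\mathcal L_t(\mathbf r')$, independent of the devices, of size at most $2^{\ell_t}$, where
\[
\ell_t=tq\se+O(\eta\log(1/\eta))N,
\]
such that $\SUCC\wedge\GOOD_t$ implies $R_{1\dots t}\in\mathcal L_t(R'_{1\dots t})$ and $\|n_{U_t}-|U_t|\bar p\|_\infty\le3\eta N$.
\end{lemma}

\begin{proof}
Each of the three sets is uniform among sets of its size and is independent of the inputs and outputs. Hoeffding's inequality and a union bound give the first claim.

On $\SUCC\wedge\GOOD_t$, the empirical distribution of all $N$ games is within $\eta$ of that of $T$, and hence within $2\eta$ of $\bar p$. So $\|n_I-|I|\bar p\|_\infty\le3\eta N$ for all three sets $I$.

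Let $w_0(r\mid b)$ be the honest distribution of $f(A)$ given $B=b$ at the key inputs, chosen arbitrarily if $b$ has probability zero. Put $w=(1-\eta)w_0+\eta/|\mathcal K|$. Let $\mathcal L_t(\mathbf r')$ consist of the strings $\mathbf r$ that have $\bot$ in the same places as $\mathbf r'$ and satisfy
\[
\sum_{j\le t:\ r'_j\ne\bot}\log\frac1{w(r_j\mid r'_j)}\ \le\ \ell_t:=tq\se+N\log\frac1{1-\eta}+3|\Sigma|\eta N\log\frac{|\mathcal K|}\eta .
\]
Each such string has probability at least $2^{-\ell_t}$ under the product of the distributions $w(\cdot\mid r'_j)$, which bounds the size of the list. For the actual keys, the sum on the left is a linear function of $n_{\{J_1,\dots,J_t\}}$ with coefficients in $[0,\log(|\mathcal K|/\eta)]$. Its value at $t\bar p$ is at most $tq(\se+\log\frac1{1-\eta})$. The bound on the counts therefore gives membership in the list.
\end{proof}

\subsection{The entropy of the next position}

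Assume from now on that $\Prob(\SUCC)\ge\delta$, and let $\Gamma$ be the state of $W_{1\dots m}E_m$ conditioned on $\SUCC$. For a given $t$, let $Z$ denote all the classical registers in $W_{1\dots t}E_t$, so that $W_{1\dots t}E_t=ZE$.

\begin{proposition}\label{prop:step}
Let $0\le t<m$. Let $\sum_z|z\rangle\langle z|\otimes G_z$ be a filter on $ZE$ that succeeds on $\Gamma$ with probability at least $2^{-\eta^4N/2}$, and let $\omega$ be the filtered state. Then
\[
H(W_{t+1}\mid W_{1\dots t}E_{t+1})_\omega\ \ge\ \log M+q\,\sH^\zeta_\mu\big(p,\lambda(t/N)\big)-\lambda(t/N)-\zeta,
\]
where $\zeta=\zeta(\eta)$ tends to $0$ with $\eta$.
\end{proposition}

\begin{proof}
Write $U=U_t$ and $n=|U|=N-k-t$. For small $\eta$ we have $n\ge(1-s)N/2$. The positions of $U$ are always listed in increasing order.

\medskip\noindent\textbf{Step 1: the conditional vectors.}
A value $z$ specifies the transcript $c$, the opened positions, the inputs $\mathbf x',\mathbf y'$ at those positions, the labels, the test outputs $\mathbf a_T,\mathbf b_T$, and Alice's key symbols $\mathbf r=r_{1\dots t}$. We define the following objects.
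\begin{itemize}
\item $\pi(z)$ is the probability of the positions, times the probability of the labels given $\mathbf x',\mathbf y'$.
\item $\Pi^A_z$ projects $\tilde A$ onto the inputs and outputs consistent with $\mathbf x',\mathbf a_T,\mathbf r$.
\item $\Pi^B_z$ projects $\tilde B$ onto the inputs and outputs consistent with $\mathbf y',\mathbf b_T$.
\item $\Theta_z$ projects $\tilde B$ onto the outputs for which $\mathbf r\in\mathcal L_t(R'_{1\dots t})$.
\end{itemize}
These projectors are diagonal in the standard basis. Set $G_z=0$ if $z$ fails the test, and put
\[
\Phi_z=\sqrt{\pi(z)}\,(\Pi^A_z\otimes\Pi^B_z\otimes G_z)\Psi_c,\qquad\Phi'_z=\Theta_z\Phi_z .
\]
Then $\theta=\sum_z\|\Phi_z\|^2$ is the probability that both the test and the filter succeed, so $\theta\ge\delta2^{-\eta^4N/2}\ge2^{-\eta^4N}$. By Lemma~\ref{lem:sampling}, $\Prob(\neg\GOOD_t)\le\eta\theta/2$ for large $N$. The same lemma shows that $\Theta_z$ removes only outcomes in $\neg\GOOD_t$. Hence $\theta'=\sum_z\|\Phi'_z\|^2\ge(1-\eta/2)\theta$. Define the state
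\[
\omega'=\frac1{\theta'}\sum_z|z\rangle\langle z|\otimes\Phi'_z\Phi_z'^*
\]
of $Z\tilde A\tilde BE$. Under $\omega'$ the event $\neg\GOOD_t$ has probability at most $\eta$, and so
\begin{equation}\label{eq:stat}
\big\|\mathbb E_{\omega'}[n_U/n]-\bar p\big\|_\infty=O(\eta).
\end{equation}

\medskip\noindent\textbf{Step 2: Alice's unopened inputs.}
Let $\Xi_c=(K^2_c\otimes K^3_c)(\Tr_{D_1}\psi\psi^*)(K^2_c\otimes K^3_c)^*$. This operator on $\tilde BE$ has trace at most $1$. For any value $\mathbf x_U$ of $X_U$, the form of $K^1_c$ gives
\[
(K^1_c)^*\,|\mathbf x_U\rangle\langle\mathbf x_U|\,\Pi^A_z\,K^1_c\ \le\ \mu(\mathbf x_U)\mu(\mathbf x')I .
\]
It follows that $\Tr_{\tilde A}\big[|\mathbf x_U\rangle\langle\mathbf x_U|\,\Phi'_z\Phi_z'^*\big]\le\mu(\mathbf x_U)\,\Xi_z$, where
\[
\Xi_z=\pi(z)\mu(\mathbf x')\,(\Theta_z\Pi^B_z\otimes G_z)\,\Xi_c\,(\Theta_z\Pi^B_z\otimes G_z)^*
\]
does not depend on $\mathbf x_U$. Since $G_z^*G_z\le I$, we have $\Tr\Xi_z\le\pi(z)\mu(\mathbf x')\Tr[\Theta_z\Pi^B_z\Xi_c]$.

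We sum this bound over $z$, starting with $\mathbf r$. Every list has at most $2^{\ell_t}$ members, so
\[
\sum_{\mathbf r}\Theta_z\le2^{\ell_t}I .
\]
The sum over $\mathbf a_T$ contributes a factor $|\mathcal A|^k$. The probabilities of the labels, and then of $\mathbf x'$, sum to $1$. The projectors $\Pi^B_z$ sum to $I$ over $\mathbf y',\mathbf b_T$. The probabilities of the positions sum to $1$, and there are at most $2^{\eta N}$ transcripts. Thus $\sum_z\Tr\Xi_z\le2^{\ell_t+\eta N}|\mathcal A|^k$. Lemma~\ref{lem:deficit}(d) gives
\begin{equation}\label{eq:leakX}
\df_{\mu^n}(X_U\mid Z\tilde BE)_{\omega'}\le\ell_t+\eta N+k\log|\mathcal A|+\log\frac1{\theta'}\le tq\se+O(\eta\log(1/\eta))N .
\end{equation}

\medskip\noindent\textbf{Step 3: Bob's unopened inputs.}
Let $\Xi'_c=(K^1_c\otimes K^3_c)(\Tr_{D_2}\psi\psi^*)(K^1_c\otimes K^3_c)^*$. In the same way, $\Tr_{\tilde B}\big[|\mathbf y_U\rangle\langle\mathbf y_U|\,\Phi'_z\Phi_z'^*\big]\le\nu(\mathbf y_U)\,\Xi'_z$, where
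\[
\Xi'_z=\pi(z)\nu(\mathbf y')\,(\Pi^A_z\otimes G_z)\,\Xi'_c\,(\Pi^A_z\otimes G_z)^* .
\]
Drop $G_z$ from the trace and sum over the labels. For fixed positions and fixed $\mathbf y'$, the projectors $\Pi^A_z$ sum to $I$ over $\mathbf x',\mathbf a_T,\mathbf r$, so this time the key symbols cost nothing. The remaining sums give $\sum_z\Tr\Xi'_z\le2^{\eta N}|\mathcal B|^k$. Therefore
\begin{equation}\label{eq:leakY}
\df_{\nu^n}(Y_U\mid Z\tilde AE)_{\omega'}=O(\eta)N .
\end{equation}

\medskip\noindent\textbf{Step 4: a random unopened position.}
The position $J_{t+1}$ is uniform in $U$, and the filter does not depend on it. Consider the unit vector
\[
\phi=\frac1{\sqrt{n\theta'}}\sum_z\sum_{j\in U}|z,j\rangle|z,j\rangle|z,j\rangle\otimes\Phi'_z .
\]
Form $\hat A,\hat B,\hat E$ by adjoining one copy of $(z,j)$ to each of $\tilde A,\tilde B,E$. Alice and Bob read their copies and measure their inputs and outputs at position $j$. Call the outcomes $(X,A)$ and $(Y,B)$.

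Tracing out either laboratory makes the other two copies of $(z,j)$ classical. So $\df_\mu(X\mid\hat B\hat E)_\phi$ is the average of the deficits of the $n$ entries of $X_U$ given $Z\tilde BE$. By Lemma~\ref{lem:deficit}(c) and (\ref{eq:leakX}),
\[
\df_\mu(X\mid\hat B\hat E)_\phi\le\frac{tq\se+O(\eta\log(1/\eta))N}{N-k-t}\le\lambda(t/N)+O(\eta\log(1/\eta)).
\]
Likewise (\ref{eq:leakY}) gives $\df_\nu(Y\mid\hat A\hat E)_\phi=O(\eta)$. Together with (\ref{eq:stat}), these are the hypotheses of Proposition~\ref{prop:single}, with $\beta=O(\eta\log(1/\eta))$ and $\lambda_{\max}=\lambda(s)$.

The label $C$ of this position determines $(X,Y)$. Given $(X,Y)$, it is uniform on $M\mu(X)\nu(Y)$ values and independent of everything else. Hence, for some $\zeta'$ that tends to $0$ with $\eta$,
\begin{align}
H(CR\mid\hat E)_\phi&=H(XY\mid\hat E)+\mathbb E\log\big(M\mu(X)\nu(Y)\big)+H(R\mid XY\hat E)\notag\\
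&=\log M-\df_{\mu\times\nu}(XY\mid\hat E)+H(R\mid XY\hat E)\notag\\
&\ge\log M+q\,\sH^{\zeta'}_\mu\big(p,\lambda(t/N)\big)-\lambda(t/N)-\zeta'.\label{eq:label}
\end{align}

\medskip\noindent\textbf{Step 5: removing $\Theta_z$.}
The same construction with $\Phi_z$ in place of $\Phi'_z$ gives the state of $W_{t+1}ZJ_{t+1}E$ under $\omega$. The projector $\Theta_z$ acts on $\tilde B$, which is traced out, and it commutes with the measurement of $Y$. So that state is a mixture in which the state of (\ref{eq:label}) has weight $\theta'/\theta\ge1-\eta$. Conditional entropy is concave, and here it lies in $[0,\log d]$. Passing to $\omega$ therefore lowers (\ref{eq:label}) by at most $\eta\log d$, and we may take $\zeta=\zeta'+\eta\log d$.
\end{proof}

\subsection{The key rate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Hoeffding's inequality, honest devices abort with probability at most $2|\Sigma|e^{-2\eta^2k}\le\delta$.

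Now suppose that $\Prob(\SUCC)\ge\delta$, and set $\alpha=1+\eta^4/(2\log d)$. For $0\le t<m$, apply Proposition~\ref{prop:chain} to $\Gamma$ with $W=W_{1\dots t}$, $V=W_{t+1}$, and side information $E_t$. Take $L$ to be the rank of $J_{t+1}$ in $U_t$. This rank is independent of $W_{1\dots t}E_t$, and $LE_t$ is equivalent to $E_{t+1}$. The resulting filter is controlled by $Z$ and succeeds with probability at least $d^{-(\alpha-1)t}\ge2^{-\eta^4N/2}$. By (\ref{eq:cont}) and Proposition~\ref{prop:step},
\[
H_\alpha(W_{1\dots t+1}\mid E_{t+1})_\Gamma-H_\alpha(W_{1\dots t}\mid E_t)_\Gamma\ \ge\ \log M+\varrho_\zeta(t/N)-\zeta-O(\eta^4),
\]
where $\varrho_\zeta(u)=q\,\sH^\zeta_\mu(p,\lambda(u))-\lambda(u)$.

The function $\varrho_\zeta$ is bounded and nonincreasing on $[0,s]$, so $\sum_{t<m}\varrho_\zeta(t/N)\ge N\int_0^s\varrho_\zeta-O(1)$. Also $\log(2/\delta^2)/(\alpha-1)=O(\eta)N$. Summing over $t$ and applying (\ref{eq:smooth}), we get
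\[
H^\delta_{\min}(C_{1\dots m}R_{1\dots m}\mid E_m)_\Gamma\ \ge\ m\log M+N\int_0^s\varrho_\zeta(u)\,du-(\zeta+O(\eta))N .
\]
The identity on $C_{1\dots m}$ is $M^m$ times a state, so moving the labels to the conditioning side costs at most $m\log M$. By data processing,
\begin{equation}\label{eq:hmin}
H^\delta_{\min}(\AliceKey\mid\Eve,\SUCC)\ \ge\ N\int_0^s\varrho_\zeta(u)\,du-(\zeta+O(\eta))N .
\end{equation}

By Lemma~\ref{lem:sampling}, $\Prob(\neg\GOOD_m\mid\SUCC)\le6|\Sigma|e^{-2\eta^4N}/\delta\le\delta$. Outside this event, Alice's key lies in Bob's list. Hence
\begin{equation}\label{eq:hzero}
H^\delta_0(\AliceKey\mid\BobKey,\SUCC)\le\ell_m\le\big(sq\se+O(\eta\log(1/\eta))\big)N .
\end{equation}
Subtract (\ref{eq:hzero}) from (\ref{eq:hmin}), and use $\lambda(u)+q\se=q\se/(1-u)$. As $\eta\to0$ we have $\zeta\to0$, and $\int_0^s\sH^\zeta_\mu(p,\lambda(u))\,du$ tends to $\int_0^s\sH_\mu(p,\lambda(u))\,du$ by monotone convergence. This proves (\ref{eq:main}) for all small $\eta$.
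\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iid}]
For (a), fix any $\mu,\nu$. By Proposition~\ref{prop:limit}, the integrand in (\ref{eq:rate}) has lower limit at least $\sH(p)-\se(p)>0$ as $u\to0$. So $\sR>0$ for small $s$.

For (b), fix $\mu,\nu,s$. Since $\se(p_j)\to0$, the corresponding values of $\lambda(s)$ tend to $0$. The integrand is smallest at $u=s$, so Proposition~\ref{prop:limit} gives $\liminf_j\sR(p_j)\ge qs\,\sH(p)$. Now let $q$ and $s$ tend to $1$.
\end{proof}

\appendix

\section{Estimates for the CHSH experiment}\label{app:chsh}

\subsection{Proof of Proposition~\ref{prop:chsh}}

Consider a strategy with dependence $\chi$. We may assume that its measurements are projective, since adding ancillas in a fixed state changes none of the quantities in Definition~\ref{def:strategy}. Let $A_0,A_1,B_0,B_1$ be the corresponding $\pm1$-valued observables.

Let $\sigma_x=\phi_x^{\hat B\hat E}$, let $\bar\sigma=(1-\gamma)\sigma_0+\gamma\sigma_1$, and put $\vartheta_x=\arccos F(\sigma_x,\bar\sigma)$ and $\varphi=\arccos F(\sigma_0,\sigma_1)$. We apply (\ref{eq:DF}) with $-2\ln\cos\vartheta\ge\vartheta^2$, then the Cauchy--Schwarz inequality, and then the triangle inequality:
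\begin{equation}\label{eq:angle}
\chi\ln2\ \ge\ (1-\gamma)\vartheta_0^2+\gamma\vartheta_1^2\ \ge\ \gamma(1-\gamma)(\vartheta_0+\vartheta_1)^2\ \ge\ \gamma(1-\gamma)\varphi^2 .
\end{equation}
By Uhlmann's theorem, after applying a unitary on $\hat A$ to both $\phi_1$ and $A_1$, we may write $\phi_1=\cos\varphi\,\phi_0+\sin\varphi\,\phi_\perp$, where $\phi_\perp$ is a unit vector orthogonal to $\phi_0$.

Let $M_0=A_0\otimes(B_0+B_1)$ and $M_1=A_1\otimes(B_0-B_1)$, so that $M_0^2+M_1^2=4I$. Put
\[
a=\langle\phi_0|M_0|\phi_0\rangle,\qquad b=\langle\phi_1|M_1|\phi_1\rangle,\qquad b'=\langle\phi_0|M_1|\phi_0\rangle .
\]
Define $Q'\ge0$ by $a+b'=2\sqrt2(1-2Q')$. This is the CHSH value of the ordinary strategy with state $\phi_0$. That strategy has the same entropy as ours, so by \cite{PAB} our entropy is at least $g(Q')$. It remains to bound $Q'$.

We have
\[
|\langle\phi_\perp|M_1|\phi_0\rangle|^2\le\|M_1\phi_0\|^2-b'^2\le4-a^2-b'^2\le4-\tfrac12(a+b')^2\le16Q'.
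\]
Expanding $\phi_1$ and using $\|M_1\|\le2$ gives
\begin{equation}\label{eq:expand}
b\ \le\ b'\cos^2\varphi+8\sqrt{Q'}\sin\varphi\cos\varphi+2\sin^2\varphi .
\end{equation}

Now take strategies that approach the infima $\sH^\zeta_\mu(p_Q,\lambda)$ as $\zeta\to0$, and pass to a subsequence along which the numbers $a,b,b',\varphi$ converge. The limits satisfy (\ref{eq:expand}), and $\sH_\mu(p_Q,\lambda)\ge g(Q')$. They also satisfy $a=b=\sqrt2(1-2Q)$ and, by (\ref{eq:angle}), $\varphi^2\le\Lambda$. Thus $b-b'=4\sqrt2(Q'-Q)$. Write $\tau=\tan\varphi$. Dividing (\ref{eq:expand}) by $\cos^2\varphi$ gives $b-b'\le8\tau\sqrt{Q'}+(2-b)\tau^2$. For $Q\le1/10$ we have $(2-b)/(4\sqrt2)\le1/6$, and so
\[
Q'-Q\le\sqrt2\,\tau\sqrt{Q'}+\tau^2/6 .
\]
Completing the square yields $\sqrt{Q'}\le\tau/\sqrt2+\sqrt{Q+2\tau^2/3}$. Since $\sin^2\varphi\le\Lambda$, we have $\tau^2\le\Lambda/(1-\Lambda)$. Hence $Q'\le Q[\Lambda]$. \qed

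\subsection{Proof of Theorem~\ref{thm:chsh}}

Here $\se=h(Q)$ and $\sH(p_Q)\ge g(Q)$. We have $g(0.071)>0.374$ and $h(0.071)<0.370$. By monotonicity, Corollary~\ref{cor:iid}(a) gives the first claim.

Next insert Proposition~\ref{prop:chsh} into (\ref{eq:rate}), use $q\le1-\gamma$, and let $\nu(2)\to1$. For $Q\le1/10$ and any $\gamma,s\in(0,1)$ with $\Lambda_s<1$, we obtain the explicit bound
\begin{equation}\label{eq:explicit}
\sR(p_Q)\ \ge\ (1-\gamma)\int_0^s\Big[g\big(Q[\Lambda_u]\big)-\frac{h(Q)}{1-u}\Big]du,\qquad\Lambda_u=\frac{u\,h(Q)\ln2}{\gamma(1-u)} .
\end{equation}
Irrational $\gamma$ are covered by continuity. The integrand is nonincreasing, so right-endpoint sums are lower bounds. Direct substitution gives the following values.
\begin{center}
\begin{tabular}{ccccc}
$Q$&$\gamma$&$u$&$Q[\Lambda_u]$ at most&integrand at least\\\hline
$0.01$&$1/2$&$0.1$&$0.0463$&$0.44$\\
&&$0.2$&$0.0847$&$0.19$\\\hline
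$0.001$&$1/3$&$0.2$&$0.0157$&$0.78$\\
&&$0.4$&$0.0392$&$0.57$\\
&&$0.6$&$0.0876$&$0.24$
\end{tabular}
\end{center}
Hence $\sR(p_{0.01})\ge\frac12\cdot0.1\cdot0.63>0.03$ and $\sR(p_{0.001})\ge\frac23\cdot0.2\cdot1.59>0.2$.

For the last claim, let $Q$ be small, put $L=\log(1/Q)$, and choose $\gamma=1-s=\sqrt Q\,L^{3/2}$. Since $h(Q)\le2QL$, for $u\le s$ we have $\Lambda_u\le2QL/(\gamma(1-u))\le2/L^2\le1/2$. Therefore
\[
Q[\Lambda_u]\le2Q+\tfrac{14}3\Lambda_u\le\bar Q_u:=\frac{12QL}{\gamma(1-u)},\qquad Q\le\bar Q_u\le12/L^2 .
\]
For $v\le1/8$ we have $\sqrt{2(1-2v)^2-1}\ge1-8v$, and so $1-g(v)\le h(4v)$. Thus $1-g(Q[\Lambda_u])\le h(4\bar Q_u)=O(L\bar Q_u)$. Finally $\int_0^sdu/(1-u)=O(L)$, so (\ref{eq:explicit}) gives
\[
1-\sR(p_Q)\le2\gamma+O(QL^3/\gamma)+O(QL^2)=O\big(\sqrt Q\,L^{3/2}\big).
\]
This completes the proof. \qed

\section{Proof of Theorem~\ref{thm:attack}}

The attack uses one EPR pair for several games. Partition the positions into blocks of bounded size. For each block, the devices share one EPR pair, and each device holds its own uniformly random \emph{spare bit}.

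Alice's device answers position $i$ as follows. If every \emph{other} position of the block has input $0$, it outputs the result of the ideal measurement for input $x_i$ on its half of the pair. Otherwise it outputs the spare bit of the block. This requires at most one measurement per block: the first case applies to every position if the block contains no input $1$, to exactly one position if it contains one, and to no position otherwise. Bob's device follows the same rule, with input $2$ in place of input $0$. Both devices then add to their $i$th output a shared uniform bit known to Eve. These masks do not change the single-game statistics.

Consider a position in a block of size $b$. With probability $q^{b-1}$, independently of its own inputs, all other positions of the block have inputs $(0,2)$, and its behavior is then $p_0$. Otherwise at least one device outputs a spare bit, and the two outputs are independent and uniform. Let $v$ be the average of $q^{b-1}$ over all positions. If $v\ge1-2Q$, let Bob's device replace each output by a fresh uniform bit with probability $1-(1-2Q)/v$. The average behavior is then exactly $p_Q$. The blocks are independent, so (a) follows from the law of large numbers.

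Within a block, all of Alice's unmasked outputs at positions with input $0$ are equal. So her outputs on any given set of key positions are determined by the masks and one bit per block. There are also at most $(q+o(1))N$ key positions, with probability $1-o(1)$. We use the better of two partitions.

\begin{enumerate}
\item Take blocks of size $b=1+\lfloor2Q/(1-q)\rfloor$, with possibly one smaller block. Then $v\ge1-(b-1)(1-q)\ge1-2Q$, and there are at most $N(1-q)/(2Q)+1$ blocks.
\item Put $\vartheta=\min\{1,2Q/(1-q)\}$. Form $\lfloor\vartheta N/2\rfloor$ pairs, and leave the other positions as singletons. Then $v\ge1-\vartheta(1-q)\ge1-2Q$, and the list has size at most $2^{(\min\{q,\,1-\vartheta/2\}+o(1))N}$. Either $q\le1-\sqrt Q$, or else $\vartheta/2\ge\min\{1/2,\sqrt Q\}=\sqrt Q$.
\end{enumerate}
This proves (b). \qed

\section{Proof of Corollary~\ref{cor:expansion}}

By the last part of Appendix~\ref{app:chsh}, we can fix $Q>0$ and $\mu,\nu,s$ such that the rate (\ref{eq:rate}) is at least $1-\xi/4$ and $H(\mu)+H(\nu)+h(s)\le\xi/8$. Run $\ParQKD$, and output Alice's raw key sorted by position. Since $H_0^\delta\ge0$, Theorem~\ref{thm:main} gives this output $\delta$-smooth min-entropy at least $(1-\xi/2)N$ for all small $\eta$, provided that $\Prob(\SUCC)\ge\delta$. Sorting does not affect the bound, because Eve knows the order.

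The sorted output does not depend on the order of $J_1,\dots,J_m$. So it suffices to sample the tuple $(X_{1\dots N},Y_{1\dots N},T,\{J_1,\dots,J_m\})$. Take $\eta$ so small that $h(k/N)\le\xi/16$. By the usual typicality bound for the inputs, this tuple lies in a fixed set of size $2^{\xi N/4}$ except with probability $2^{-c_0N}$, where $c_0>0$ does not depend on $\eta$. By rounding probabilities, we can sample it from $\lfloor\xi N/2\rfloor$ uniform bits with total variation error at most $2^{-c_0N}+2^{1-\xi N/4}$. For small $\eta$ and large $N$ this is at most $\delta^3/4$.

With this sampler, honest devices abort with probability at most $2\delta$. Suppose that arbitrary devices are accepted with probability at least $2\delta$. Then they are accepted with probability at least $\delta$ under exact sampling. The two states conditioned on acceptance are within trace distance $\delta^2/2$, and hence within purified distance $\delta$. So the output has $2\delta$-smooth min-entropy at least $(1-\xi/2)N$ given Eve. Conditioning also on the classical seed lowers smooth min-entropy by at most the length of the seed \cite[Lemma 6.8]{Tom}, which leaves at least $(1-\xi)N$. We may take $c=\eta^5/2$. \qed

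\end{document}
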